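\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Vk}{\mathcal V}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ok}{\mathcal O}
\newcommand{\Tk}{\mathcal T}
\newcommand{\Proof}{\noindent{\sc Proof. }}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Substitution tilings with purely absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Substitutions of Rudin--Shapiro type have an absolutely continuous spectral component, but it is always accompanied by a singular one. Whether the singular part can be absent from a substitution tiling has remained open. In this paper we construct, for every $d\ge2$, a primitive substitution on finitely many convex polytopes in $\R^d$, of finite local complexity up to rigid motions, whose tiling dynamics has purely absolutely continuous spectrum. No such substitution exists for $d=1$. The proof uses a criterion, `rare coincidence', which is a quantitative opposite of the simultaneous coincidence of Akiyama and Lee. As a consequence, finitely many matching rules can force an unweighted point set whose diffraction is absolutely continuous outside the origin.
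\end{abstract}

\section{Introduction}

Our purpose is to decide how smooth the spectrum of a substitution tiling can be. The motivation goes back to Ruelle \cite{Ru}, who asked whether there are `turbulent crystals', that is, ordered states of matter with diffuse diffraction. Berend and Radin \cite{BR} transferred this question to tilings and found models without discrete spectrum. The strongest form of spectral disorder is purely absolutely continuous spectrum. The problem we consider is whether a tiling generated by one finite substitution rule can have it.

For tiles in finitely many orientations the answer is known. The Rudin--Shapiro substitution \cite{Qu} and its higher dimensional versions by Frank \cite{Fr} have a Lebesgue component together with a discrete one. Some singular component is unavoidable, since primitive substitution systems of translational finite local complexity are never mixing \cite{DK,So}. In particular the answer is negative in dimension one.

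This obstruction disappears for the pinwheel tiling \cite{Ra} and the quaquaversal tiling \cite{CR}, whose tiles have dense orientations. Rotational symmetry excludes Bragg peaks outside the origin \cite{Ra2,MPS}, but it gives no information in the radial direction. Numerical studies of the pinwheel tiling suggested sharp rings on a diffuse background \cite{BFG,GD}, and the question of an absolutely continuous component is recorded in \cite[\S2.3]{Ad}. A recent account is given in \cite{KS}. As far as we know, no substitution tiling in any dimension has been shown to have purely absolutely continuous spectrum.

We prove that \emph{a primitive substitution tiling of finite local complexity with purely absolutely continuous spectrum exists in $\R^d$ if and only if $d\ge2$} (Theorem \ref{main}). With the theorem of Goodman-Strauss \cite{GS}, this gives matching rules which force absolutely continuous diffraction outside the origin (Corollary \ref{rules}).

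Our criterion resembles an idea of Akiyama and Lee \cite{AL}. They superimpose all prototiles in positions compatible with the return vectors, inflate them together, and control their common part through the densities of pairwise overlaps. In their setting pure discrete spectrum makes the common part large. In \S3 we use an orthogonal projection analogous to the common part, and define rare coincidence by requiring this projection to be small. In \S4 we show that rare coincidence implies absolute continuity for a class of substitutions modelled on polycrystals. In \S5 we choose rotations for which coincidence is rare.

Several ideas are borrowed. The arrangement of the grains is a Rudin--Shapiro pattern, as in \cite{Qu,Fr}. The use of curvature in \S4 is in the spirit of Falconer's work on distance sets \cite{Fa} and Kaufman's on non-linear images of self-similar measures \cite{Ka}. For $d\ge3$ we use Kesten's spectral gap \cite{Ke}. For $d=2$ no such gap exists, and we adapt the argument of Stewart \cite{St} on non-zero digits.

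We point out two limitations. Our expansion factors are enormous, and the method does not apply to the classical examples above. Also, Corollary \ref{rules} concerns the tiles forced by the matching rules. We make no claim about the spectrum of the auxiliary markings.

\section{Preliminary}

\subsection{Tiles and tilings}

The \emph{prototiles} are finitely many convex polytopes $P_\tau\subset\R^d$. A \emph{tile} of type $\tau$ is a copy $t+\rho P_\tau$, where the rigid motion $(t,\rho)\in\R^d\times SO(d)$ is part of the data. A \emph{substitution} with factor $\lambda>1$ dissects each $\lambda P_\tau$ into tiles, its \emph{children}. It is extended equivariantly under rigid motions, and $n$ iterations give the \emph{supertiles} of level $n$. It is \emph{primitive} if all supertiles of some level contain all types. It has \emph{finite local complexity} (FLC) if supertiles contain only finitely many pairs of touching tiles up to rigid motions.

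Let $X$ be the space of tilings all of whose finite patches occur in supertiles. We call a tiling \emph{hierarchical} if for each $n$ it can be partitioned into supertiles of level $n$. Every tiling in $X$ is hierarchical.

Starting from a type $\tau_0$, choose a child with probability proportional to its volume, then a child of this child, and so on. We call this Markov chain the \emph{descent}. Its $s$-th step yields a type $\tau_s$ and a rotation $\rho^{(s)}$ relative to the parent. For a primitive substitution let $(w_\tau)$ be the stationary law of the types. We call the substitution \emph{isotropic} if the law of $(\tau_s,\rho^{(1)}\cdots\rho^{(s)})$ tends to $w\times\text{Haar}$ for every $\tau_0$.

In the rest of this section the substitution is primitive, isotropic and has FLC. Since boundaries of large supertiles are negligible, each patch has the same frequency in all hierarchical tilings, with uniformly distributed orientation. Hence $X$ has a unique translation invariant probability measure $\mu$ (see \cite{Ra2,FR}).

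\subsection{Spectrum and diffraction}

Write $e(t)=e^{2\pi it}$. The spectral measure $\sigma_f$ of $f\in L^2(X,\mu)$ is defined by
\[
\int f(\Tk-y)\overline{f(\Tk)}\,d\mu(\Tk)=\int e(\xi\cdot y)\,d\sigma_f(\xi).
\]
The spectrum is \emph{purely absolutely continuous} if $\sigma_f$ is absolutely continuous on $\R^d$ whenever $\int f\,d\mu=0$.

Choose an interior reference point in each prototile. Each hierarchical tiling then gives a Delone set $\Lambda$, and all these sets have the same diffraction measure $\widehat\gamma$. For $\varphi\in C_c(\R^d)$ the function $\sum_{x\in\Lambda}\varphi(-x)$ on $X$ has spectral measure $|\widehat\varphi|^2\widehat\gamma$ \cite{Dw}. So purely absolutely continuous spectrum implies that $\widehat\gamma-{\rm dens}(\Lambda)^2\delta_0$ is absolutely continuous.

\subsection{Functions of supertiles}

Let $\widetilde X$ be the space of sequences $T_0\subset T_1\subset\cdots$ of supertiles containing the origin, where $T_n$ has level $n$ and is a child of $T_{n+1}$. We give it the probability measure under which
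\[
T_n=\rho\lambda^n(P_\tau-x),
\]
with $\tau$ distributed by $w$, $x$ uniform in $P_\tau$, and $\rho$ independent and Haar distributed. These laws are consistent. By the Borel--Cantelli lemma the distance from $0$ to $\partial T_n$ tends to infinity almost surely. Thus rigid motions act on $\widetilde X$ and preserve its measure, and $(X,\mu)$ is a factor of $\widetilde X$. It suffices to study $\widetilde X$.

Let $\Kk=L^2(SO(d))$, with the right regular representation $\kappa$. The functions of $T_n$ are identified, through $f=h_\tau(x)(\rho)$, with the elements of
\[
\Vk=\bigoplus_\tau L^2(P_\tau;\Kk),\qquad \|h\|^2=\sum_\tau w_\tau\|h_\tau\|^2 .
\]
Each $P_\tau$ carries normalized Lebesgue measure, and accordingly
\[
\widehat h_\tau(\xi)=|P_\tau|^{-1}\int_{P_\tau}h_\tau(x)e(-\xi\cdot x)\,dx .
\]
Regarding a function of $T_n$ as a function of $T_{n+1}$ gives an isometry $U$ of $\Vk$:
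\[
(Uh)_\tau(x)=\kappa(\rho)\,h_{\tau'}(\rho^{-1}(\lambda x-t))\quad\text{if $\lambda x$ is in the child $t+\rho P_{\tau'}$.}
\]
A \emph{test function} is a smooth $f\in\Vk$ such that each $f_\tau$ is compactly supported in the interior of $P_\tau$ and $\widehat f_\tau(0)=0$. We regard it as a function of $T_0$.

\begin{lemma}\label{reduce}
Suppose that for every test function $f$ the image of $\sigma_f$ under $\xi\mapsto|\xi|$ is absolutely continuous on $(0,\infty)$. Then the spectrum is purely absolutely continuous.
\end{lemma}

\Proof
A test function has integral zero over each tile, so $\sigma_f(\{0\})=0$. Let $f^\rho$ be its rotate by $\rho$. The measure $\int\sigma_{f^\rho}\,d\rho$ is rotation invariant with absolutely continuous radial part, so it vanishes on every Lebesgue null set $N$. Since $\sigma_{f^\rho}(N)$ is continuous in $\rho$, we get $\sigma_f(N)=0$.

By density and rescaling, every function of $T_n$ with mean zero in $x$ has absolutely continuous spectral measure. Such functions approximate every function of integral zero. Indeed the functions of the $T_n$ are dense, and by isotropy $\widehat{U^kh}_\tau(0)$ tends in $\Kk$ to the constant $\int h$. \qed

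\section{Polycrystal substitutions and rare coincidence in $\R^d$}

Fix a list $\rho_1,\dots,\rho_A\in SO(d,\Q)$ which generates a dense subgroup of $SO(d)$. Repetitions are allowed, and $A$ is a power of $2$. Let $Q$ be a common denominator of the entries. For a large integer $M$ put
\[
L=Q^M,\qquad q=\text{the least power of $A$ with }q\ge L^{100},\qquad\lambda=qL .
\]
Throughout, $C$ denotes constants that depend only on $d$ and the list, and \emph{not on $M$}. Constants $C_f$ may also depend on $M$, on a test function $f$, and on fixed cut-off functions.

Identify both the labels $1,\dots,A$ and the digits in base $A$ with the field $\mathbb F_A$. For $x\in\{0,\dots,q-1\}^d$, list all digits of all coordinates as $x_0,\dots,x_l$, and set
\[
a(x)=x_0+x_1x_2+x_2x_3+\dots+x_{l-1}x_l .
\]

\begin{lemma}\label{flat}
All labels occur equally often, and for all $a$ and $\xi$,
\[
\Big|\sum_x\big(1_{a(x)=a}-A^{-1}\big)e(\xi\cdot x)\Big|\le Aq^{d/2}.
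\]
\end{lemma}

\Proof
The term $x_0$ gives the first claim. For the second it suffices to bound $\sum_x\chi(a(x))e(\xi\cdot x)$ for a non-trivial additive character $\chi$. The exponential factorizes over the digits, and the matrix $A^{-1/2}(\chi(uv))_{u,v}$ is unitary. So the sum over $x_1,\dots,x_l$ has modulus at most $A^{(l+1)/2}=q^{d/2}$. \qed

\medskip

Put $\rho_0=I$ and let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis. The hyperplanes
\[
x\cdot\rho_a\mathbf e_i\in Q^{-1}\Z\qquad(0\le a\le A,\ 1\le i\le d)
\]
form a $\Z^d$-periodic arrangement. We call the closures of its complementary components \emph{chambers}. Our prototiles are the cube $P_0=[0,1]^d$ and the chambers $P_\tau$ $(\tau\ne0)$ contained in it. Every chamber is regarded as a tile $z+P_\tau$ with $z\in\Z^d$.

Each cube $\rho_a(z+P_0)$ with $z\in\Z^d$ is a union of chambers, and so is each integer dilate $F$ of a prototile. To \emph{fill $F$ in direction $\rho_a$} means to take all these cubes that lie in $F$ at distance at least $1$ from $\partial F$, and to divide the rest of $F$ into chambers. The \emph{grain} $G_a$ is $LP_0$ filled in direction $\rho_a$.

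\begin{defi}
The \emph{polycrystal substitution} divides $\lambda P_0$ into the grains $Lx+G_{a(x)}$, $x\in\{0,\dots,q-1\}^d$. For $\tau\ne0$ it fills $\lambda P_\tau$ in direction $I$.
\end{defi}

Each step of the descent leads to a chamber with probability at most $C/L$. In particular $w_0\ge1/2$ for large $M$.

\begin{lemma}
For large $M$ the polycrystal substitution is primitive, isotropic and has FLC.
\end{lemma}

\Proof
The cube has children of all types, and every chamber has both cubes and chambers as children. This gives primitivity.

We claim that touching tiles have relative position $x\mapsto\rho x+t$ with $\rho=\rho_a^{\pm1}$ for some $0\le a\le A$ and $t\in\Z^d+\rho\Z^d$. This holds for siblings, since cubes of different grains do not touch. Touching children of different parents are unrotated chambers. For them $\rho$ is inherited from the parents, and $t$ becomes an element of $\lambda t+\Z^d+\rho\Z^d$. The claim follows by induction. As $t$ is bounded and lies in $Q^{-1}\Z^d$, FLC holds.

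For isotropy, twist the transition matrix of the descent by a non-trivial irreducible representation $\varrho$ of $SO(d)$. We must exclude an eigenvector $(u_\tau)$ with eigenvalue $|\theta|=1$. By primitivity and strict convexity, it would satisfy $\varrho(\rho)u_{\tau'}=\theta u_\tau$ for every child $t+\rho P_{\tau'}$ of $P_\tau$. The unrotated children force $\theta=1$ and $u_\tau=u_0$. Then $u_0$ is fixed by all $\varrho(\rho_a)$, contrary to density. \qed

\medskip

Define an orthogonal projection $B$ of $\Vk$ as follows. It is the identity on the chamber components. On the cube component it keeps the Fourier modes in $q\Z^d$. Thus $BUh$ is obtained from $Uh$ by replacing the function on each grain by the average of the functions on $G_1,\dots,G_A$.

\begin{defi}\label{rare}
Put $\varepsilon=9^{-400}$ and $\alpha=6000$. The substitution admits \emph{rare coincidence} if for every test function $f$,
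\begin{equation}\label{eq:rare}
\|BU^\ell h\|\le\varepsilon\|h\|+C_f\,\ell^{-\alpha}
\end{equation}
for all $\ell\ge1$ and all $h$ obtained from $f$ by a finite, possibly empty, word in $U$ and $BU$.
\end{defi}

\begin{remark}
The grains have the same support, and their lattices of cubes share the periods $Q\Z^d$. The projection $B$ superimposes their inflations. On a tile common to all of them, that is, on a simultaneous coincidence in the sense of \cite{AL}, the functions $BU^\ell f$ and $U^\ell f$ agree. So (\ref{eq:rare}) says that even approximate simultaneous coincidences carry little mass.
\end{remark}

We next record the action on Fourier transforms. Divide the children into \emph{classes} $c$: by type if the parent is a chamber, and by grain label and type if it is the cube. A class has a type $\tau_c$, a rotation $\rho_c$ and a descent probability $p_c$. For $V=U$, $BU$ or $(1-B)U$ we have
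\begin{equation}\label{eq:rec}
\widehat{Vh}_\tau(\xi)=\sum_c m_c^V(\xi)\,\kappa(\rho_c)\,\widehat h_{\tau_c}(\rho_c^{-1}\xi/\lambda),
\end{equation}
with at most $C$ terms. Each $m^V_c$ is a combination of exponentials $e(-\xi\cdot t/\lambda)$ with $t\in Q^{-1}\Z^d$ and $|t|\le C\lambda$, and its coefficients have absolute sum at most $2$. For the class $c=(a,\tau')$ of the cube,
\begin{equation}\label{eq:mult}
m_c^V(\xi)=\Big(q^{-d}\sum_x\theta_a^V(x)\,e(-\xi\cdot x/q)\Big)\Big(|P_{\tau'}|L^{-d}\sum_te(-\xi\cdot t/\lambda)\Big).
\end{equation}
Here $t$ runs over the positions of the tiles of type $\tau'$ in $G_a$, and $\theta^V_a(x)$ is $1_{a(x)=a}$, $A^{-1}$ or their difference, respectively. Since $(1-B)Uh$ has no chamber components, Lemma \ref{flat} gives for all classes
\begin{equation}\label{eq:bounds}
|m_c^U|,\ |m_c^{BU}|\le p_c,\qquad |m_c^{(1-B)U}|\le Aq^{-d/2}.
\end{equation}

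Finally, for $\varphi\in L^2(\R^d/\Z^d;\Kk)$ put
\[
W\varphi(x)=A^{-1}\sum_{a=1}^A\kappa(\rho_a)\,\varphi(\lambda\rho_a^{-1}x).
\]
This is a contraction. Extending Fourier coefficients by zero outside $\Z^d$, we have
\begin{equation}\label{eq:W}
\|\widehat{W\varphi}(\xi)\|\le A^{-1}\sum_a\|\widehat\varphi(\rho_a^{-1}\xi/\lambda)\|.
\end{equation}
Let $h^{\rm ch}$ denote $h$ with its cube component set to zero.

\begin{lemma}\label{approx}
If $h\in U\Vk$, then $\|h^{\rm ch}\|+\|(BUh)_0-Wh_0\|\le CL^{-1/2}\|h\|$.
\end{lemma}

\Proof
Each chamber type occurs at least $L^{d-1}$ times in each grain, so $w_\tau\ge1/(CL)$. In the stationary descent a chamber has probability at most $C/L$, and two successive chambers have probability at most $C/L^2$. Hence, given the type of a child, its parent is a chamber with probability at most $C/L$. This bounds $\|h^{\rm ch}\|$.

On the rotated cubes of a grain with label $a$, the function $(Uh)_0$ agrees with $\kappa(\rho_a)h_0(\lambda\rho_a^{-1}x)$. The rest of the grain is covered by $CL^{d-1}$ rotated unit cubes. So the difference $(BUh)_0-Wh_0$ has norm at most $CL^{-1/2}\|h_0\|+C\|h^{\rm ch}\|$. \qed

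\section{From rare coincidence to absolutely continuous spectrum}

Put $\delta=1/100$ and fix a test function $f$. For $S\subset\{1,\dots,n\}$ let $F^S=V_n\cdots V_1f$, where $V_j=BU$ for $j\in S$ and $V_j=(1-B)U$ otherwise. Then $U^nf=\sum_SF^S$. We first show that the large sets $S$ can be discarded.

\begin{lemma}\label{sample}
Assume rare coincidence. Then there are $b_S\in[0,1]$ such that $g_n=\sum_{|S|\le\delta n}b_SF^S$ satisfies $\|U^nf-g_n\|\le C_fn^{-2}$.
\end{lemma}

\Proof
The vector $F_j=\sum_{|S|=j}F^S$ is the coefficient of $z^j$ in $((1-B+zB)U)^nf$. Since $1-B+zB$ is unitary for $|z|=1$, we have $\|F_j\|\le\|f\|$.

Draw $k=\lceil2400\log n\rceil$ independent uniform samples from $\{1,\dots,n\}$. Let $\psi(|S|)$ be the probability that at least $\delta k/2$ of them lie in $S$, and put $b_S=1-\psi(|S|)$. For $j>\delta n$, Chernoff's bound gives $1-\psi(j)\le e^{-\delta k/8}\le n^{-3}$. Hence
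\[
\|U^nf-g_n\|\le n^{-2}\|f\|+\Big\|\sum_S\psi(|S|)F^S\Big\|.
\]
Expand the indicator of the event defining $\psi$ as a polynomial in the indicators that the individual samples lie in $S$. This gives at most $3^k$ signed monomials, each involving at least $\delta k/2$ samples. If $J$ is the set of their values, the monomial contributes $\sum_{S\supset J}F^S$. This is the word with $BU$ at the positions in $J$ and $U$ elsewhere, applied to $f$.

Call a sample isolated if its distance from $0$ and from all other samples is at least $\sqrt n$. Suppose that at most $\delta k/4$ samples are not isolated. Applying (\ref{eq:rare}) at each isolated sample, we bound each contribution by $\varepsilon^{\delta k/4}\|f\|+C_fkn^{-\alpha/2}$.

In the opposite case, at least $\delta k/12$ samples fall within $\sqrt n$ of $0$ or of an earlier sample, since each of these spoils at most two previously isolated ones. This has probability at most $2^k(3k/\sqrt n)^{\delta k/12}$. Altogether
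\[
\Big\|\sum_S\psi(|S|)F^S\Big\|\le C_f3^k\Big(9^{-k}+kn^{-3000}+2^k(3k/\sqrt n)^{\delta k/12}\Big).
\]
As $3^k\le3n^{2700}$, this is at most $C_fn^{-2}$. \qed

\medskip

Fix $\chi\in C_c^\infty(0,\infty)$. For a measure or density $\nu$ on $\R^d$, let $\nu^\chi$ be the image of $\chi(|\xi|)\nu$ under $\xi\mapsto|\xi|$. Let $n$ be large and even, and put $R=\lambda^n$ and $S_n=R^{1-\delta}$. Choose a smooth even function $\beta$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\Delta_n$ be the convolution operator on $\R$ with multiplier $\beta(t/S_n)-\beta(t/S_{n-2})$. These operators are uniformly bounded on $L^1$. We call a quantity \emph{negligible} if it is $O(R^{-k})$ for every $k$.

The next lemma is the source of smoothing in the radial direction.

\begin{lemma}\label{sphere}
Let $Y(\xi)=\sum_vc_ve(-v\cdot\xi)$, where $v\in\sqrt R\,Q^{-n/2}\Z^d$ and $|v|\le CR$. Let $Z$ be the Fourier transform of a function $b$ supported in $|y|\le C\sqrt R$, with $\|b\|_1\le R^C$. If $|Y|,|Z|\le K^2$ and $K\ge1$, then
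\[
\|\Delta_n(YZ)^\chi\|_1\le C_fC^nK^4R^{3d\delta-(d-1)/4}.
\]
\end{lemma}

\Proof
By Parseval's identity $\sum|c_v|^2\le K^4$. The density of $(YZ)^\chi$ is $\chi(r)r^{d-1}\sum_vc_vJ_v(r)$, where
\[
J_v(r)=\int b(y)\int_{S^{d-1}}e(-r\theta\cdot(v+y))\,d\theta\,dy .
\]
If $|v|\le R^{1-2\delta}$, the frequencies $\theta\cdot(v+y)$ are $O(R^{1-2\delta})$, whereas the multiplier of $\Delta_n$ vanishes for $|t|\le S_{n-2}$. These $v$ contribute $K^2$ times a negligible quantity.

Let now $|v|>R^{1-2\delta}$ and $r\in{\rm supp}\,\chi$. By the Bessel asymptotics the inner integral is
\[
\sum_\pm e(\pm r|v+y|)\,s_\pm(r|v+y|),\qquad s_\pm^{(k)}(t)=O(t^{-(d-1)/2-k}).
\]
Let $u_\pm(y)$ be these two terms, multiplied by a smooth cut-off at scale $\sqrt R$ which equals $1$ on the support of $b$. Then $|J_v(r)|\le K^2\sum_\pm\|\widehat u_\pm\|_1$. The last norms do not change if we substitute $y=\sqrt R\,z$ and remove the affine part of the phase. The remaining phase is
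\[
\pm r\big(|v+\sqrt R\,z|-|v|-\sqrt R\,z\cdot v/|v|\big),
\]
and its derivatives on $|z|\le C$ are $O(R/|v|)=O(R^{2\delta})$. The $L^1$ norm of a Fourier transform is bounded by the Sobolev norm of order $d$. Hence
\begin{equation}\label{eq:J}
|J_v(r)|\le C_fK^2R^{2d\delta}|v|^{-(d-1)/2}\le C_fK^2R^{3d\delta-(d-1)/2}.
\end{equation}

Integration by parts in $r$ shows that the inner product of $\chi r^{d-1}J_v$ and $\chi r^{d-1}J_{v'}$ is negligible unless $\big||v|-|v'|\big|\le C\sqrt R$. For each $v$, at most $C^nR^{(d-1)/2}$ lattice points $v'$ satisfy this inequality. By (\ref{eq:J}), the sum over $|v|>R^{1-2\delta}$ therefore has squared $L^2$ norm at most
\[
C_fC^nR^{(d-1)/2}\cdot K^4\cdot K^4R^{6d\delta-(d-1)} .
\]
Its support is a fixed compact set, so the $L^1$ bound follows. \qed

\begin{theorem}\label{criterion}
Fix the list of rotations. For all sufficiently large $M$, rare coincidence of the polycrystal substitution implies purely absolutely continuous spectrum.
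\end{theorem}

\Proof
By Lemma \ref{reduce} it suffices to prove, for every test function $f$ and every $\chi$, that
\begin{equation}\label{eq:sum}
\sum_{n\ \rm even}\|\Delta_n\sigma_f^\chi\|_1<\infty .
\end{equation}
Indeed the series $\sum\Delta_n\sigma_f^\chi$ telescopes, as a distribution, to $\sigma^\chi_f$ minus an integrable function. For $h\in\Vk$ put
\[
I_h(\xi)=\sum_\tau w_\tau|P_\tau|R^d\,\|\widehat h_\tau(R\xi)\|^2 .
\]
By Plancherel's theorem $\|I_h-I_g\|_1\le\|h-g\|(\|h\|+\|g\|)$.

First we compare $\sigma_f$ with $I_{U^nf}$. For $|\phi|\le1$ put $\psi(\xi)=\chi(|\xi|)(\Delta_n\phi)(|\xi|)$. This function has fixed compact support, and its derivatives of order $k$ are $O(S_n^k)$. So its radial convolution kernel can be truncated to the ball of radius $R^{1-\delta/2}$ with negligible $L^1$ error. The truncated kernel acts boundedly on $L^2(\widetilde X)$ and on $L^2(\R^d)$, uniformly in $n$ and $\phi$.

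Up to this error, $\int\psi\,d\sigma_f$ is obtained by convolving $f$ with the truncated kernel and pairing with $f$. The integral $\int\psi I_{U^nf}$ is obtained in the same way after setting the function to zero outside $T_n$. The two convolutions agree unless the origin is within $R^{1-\delta/2}$ of $\partial T_n$, an event of probability at most $CR^{-\delta/2}$. Since $f$ is bounded, the Cauchy--Schwarz inequality and duality give
\[
\|\Delta_n(\sigma_f-I_{U^nf})^\chi\|_1\le C_fR^{-\delta/4}.
\]
By Lemma \ref{sample} we may next replace $U^nf$ by $g_n$, at the summable cost $C_fn^{-2}$.

It remains to estimate $I_{g_n}$. Iterating (\ref{eq:rec}) expresses $R^{d/2}\widehat g_{n,\tau}(R\xi)$ as a sum of at most $C^n$ terms, with coefficients in $[0,1]$. Each term is a product of $n$ factors $\lambda^{d/2}m_c^V$ and a rotated component of $\widehat f$. Write it as $Y_iZ_i$, where $Y_i$ is the product of the factors from the upper $n/2$ levels.

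The frequencies of $Y_i$ lie in $\sqrt R\,Q^{-n/2}\Z^d$ and have length at most $CR$. The $\Kk$-valued function $Z_i$ is the Fourier transform of a function supported in $|y|\le C\sqrt R$, of $L^1$ norm at most $R^C$. At most $\delta n$ factors come from $BU$, and $\lambda/q\le\lambda^\delta$. So (\ref{eq:bounds}) gives
\[
|Y_i|,\ \|Z_i\|\le K:=C_fC^nR^{d\delta}.
\]
Apply Lemma \ref{sphere} to each pair $Y=Y_i\overline{Y_j}$, $Z=\langle Z_i,Z_j\rangle$. For $d\ge2$ we obtain
\[
\|\Delta_nI_{g_n}^\chi\|_1\le C_fC^nR^{7d\delta-(d-1)/4}\le C_f(C\lambda^{-1/10})^n .
\]
The constant $C$ does not depend on $M$, so (\ref{eq:sum}) holds for large $M$. \qed

\section{From rational rotations to rare coincidence}

We now choose the rotations. All $h$ in Definition \ref{rare} satisfy $\|h\|\le\|f\|$ and $\widehat h_\tau(0)=0$. In particular it suffices to prove (\ref{eq:rare}) for large $\ell$.

\subsection{Dimension at least three}

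\begin{lemma}\label{high}
For $d\ge3$ there is a list of rotations for which rare coincidence holds for all large $M$.
\end{lemma}

\Proof
The rotations of $\R^3$ by $\arccos(3/5)$ about two coordinate axes generate a free group of rank two \cite{Sw}. Stabilizers of non-zero vectors are abelian, hence amenable. So the representation on $\ell^2(\Q^3\setminus\{0\})$ is weakly contained in the regular one. By \cite{Ke}, the average of the two generators and their inverses has norm at most $\sqrt3/2$ there.

List these four rotations for every triple of coordinates of $\R^d$. They generate a dense subgroup of $SO(d)$. Add copies of $I$ until these form at least half of the list and its length is a power of $2$. The average of this list is a positive operator on $\ell^2(\Q^d\setminus\{0\})$. Its norm is less than $1$, since every non-zero vector has non-zero projection to some triple.

Our final list consists of all products of $k$ entries, with $k$ so large that its average has norm at most $\varepsilon/4$. For $\ell\ge2$, Lemma \ref{approx} and (\ref{eq:W}) give $\|BU^\ell h\|\le(\varepsilon/2+CL^{-1/2})\|h\|$. \qed

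\subsection{The plane}

Planar rotations commute, so their averages have norm $1$. We use instead a random walk of high rank, together with divisibility of the frequencies.

Identify $\R^2$ with $\mathbb C$ and put $\Ok=\Z[i]$. Let $D=8(\alpha+1)$, and choose distinct primes $p_\nu=\varpi_\nu\overline\varpi_\nu\equiv1\pmod4$ for $1\le\nu\le D$. Let $v_\nu$ be the valuation at $\varpi_\nu$. For a power $N\ge2$ of $2$, our list consists of the rotations
\[
\omega^g=\prod_\nu(\varpi_\nu/\overline\varpi_\nu)^{g_\nu},\qquad g\in\{0,\dots,N-1\}^D .
\]
Thus $A=N^D$, and we take $Q=(p_1\cdots p_D)^N$. Put $\Gamma=\lambda Q$ and $b=\lceil\log_2\Gamma\rceil\le CM$. For $M\ge5$ we have the following facts about the numbers $\lambda\rho$, with $\rho$ in the list.
\begin{itemize}
\item Each is a Gaussian integer dividing $\Gamma$, and $M\le v_\nu(\lambda\rho)\le b$.
\item A product of two of them is divisible by $\Gamma$, and a product of three by $\Gamma^2$.
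\end{itemize}
Let $\Ok_k$ be the set of Gaussian integers divisible by none of the $\varpi_\nu^k$. Since $v_\nu(\omega^g)=g_\nu$,
\begin{equation}\label{eq:box}
\#\{g\in\Z^D:\ \xi\omega^{-g}\in\Ok_k\}\le k^D\qquad(\xi\in\Q(i)).
\end{equation}
Below, $o(1)$ denotes a quantity tending to zero uniformly as $M\to\infty$ with $N$ fixed.

\begin{lemma}\label{gain}
Let $c=(a,0)$ be a class of cubes in the cube, and let $V=U$ or $BU$. Then $m^V_c(\xi)=o(1)$ in each of the following cases:
\begin{enumerate}
\item[\rm(i)] ${\rm dist}(\xi,\lambda\rho_a\Ok)\ge\sqrt q$;
\item[\rm(ii)] ${\rm dist}(\xi,\Ok\setminus\lambda\rho_a\Ok)\le1/\sqrt q$.
\end{enumerate}
\end{lemma}

\Proof
By Lemma \ref{flat} the first factor of (\ref{eq:mult}) is $A^{-1}q^{-2}\sum_xe(-\xi\cdot x/q)+o(1)$. It is $o(1)$ if ${\rm dist}(\xi,q\Ok)\ge\sqrt q$, or if $\xi$ is within $1/\sqrt q$ of $\Ok\setminus q\Ok$.

In the remaining cases $|\xi-qy|\le\sqrt q$ for some $y\in\Ok\setminus L\rho_a\Ok$. Up to $o(1)$, the second factor is then the average of $e(-y\cdot t/L)$ over $t\in\rho_a\Ok/L\Ok$. This character is non-trivial, so its average is zero. \qed

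\medskip

Let $h^{(0)}=f$ and $h^{(j)}=V_jh^{(j-1)}$, where each $V_j$ is $U$ or $BU$. Put $z_j(\xi,\tau)=\|\widehat{h^{(j)}}_\tau(\xi)\|$ and
\[
\|z\|_\Lambda^2=\sum_\tau w_\tau\sum_{\xi\in\Lambda}z(\xi,\tau)^2 .
\]
Put $H_j=\|h^{(j)}\|$ for $j\ge0$. For $j<0$ let $H_j$ be a sufficiently large constant $C_f$, so that $H_j$ is non-increasing. We use the Plancherel--P\'olya inequality: if $\varphi$ is supported in the unit square and $\Lambda$ is a square lattice of spacing $\eta$, in any orientation, then
\begin{equation}\label{eq:PP}
\sum_{\xi\in\Lambda}\|\widehat\varphi(\xi)\|^2\le C_0(1+\eta^{-2})\|\varphi\|^2 .
\end{equation}
Here and below $C_0$ denotes absolute constants.

Run the descent from $\tau_0$ at level $j$, with classes $c_s$, and put $\xi_s=\xi_{s-1}/(\lambda\rho^{(s)})$. Let $\phi_s=|m_{c_s}^{V_{j-s+1}}(\xi_{s-1})|/p_{c_s}\le1$. By (\ref{eq:rec}), for $u\le j$,
\begin{equation}\label{eq:path}
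z_j(\xi_0,\tau_0)\le\E\big[\phi_1\cdots\phi_u\,z_{j-u}(\xi_u,\tau_u)\big].
\end{equation}
The next lemma says that there is little mass on frequencies which are highly divisible by one prime but not divisible by $\Gamma$.

\begin{lemma}\label{digits}
For large $M$, all $u\ge M$, $k=3bu$ and all $j,\nu$,
\[
\|z_j\|_{\varpi_\nu^k\Ok\setminus\Gamma\Ok}\le Cu^{-D}H_{j-u}.
\]
If $u>j$, the same bound holds on all of $\varpi_\nu^k\Ok$.
\end{lemma}

\Proof
The law of the descent does not depend on $\xi_0$. For a fixed path and $s\le u$, as $\xi_0$ runs over $\varpi_\nu^k\Ok$, the point $\xi_s$ runs over a square lattice of spacing at least $\Gamma^{2u}$. If $u>j$, we descend to level $0$ and use that $\widehat f$ vanishes at $0$ and decreases rapidly. If $u\le j$, then by (\ref{eq:path}), the Cauchy--Schwarz inequality, stationarity of $w$ and (\ref{eq:PP}), it suffices to prove
\begin{equation}\label{eq:prod}
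\E[\phi_1\cdots\phi_u]\le u^{-2D}\qquad(\xi_0\in\varpi_\nu^k\Ok\setminus\Gamma\Ok).
\end{equation}

Let $2\le s\le u$. Then $\xi_s\notin\Ok$, because $\xi_0\notin\Gamma\Ok$. Let $y_s$ be a Gaussian integer nearest to $\xi_s$. The number $\Gamma^s(\xi_s-y_s)$ is a non-zero Gaussian integer of modulus at most $\Gamma^s$, so $v_\nu(\xi_s-y_s)\le bs$. Since $v_\nu(\xi_s)\ge k-bs>bs$, we get $v_\nu(y_s)\le bs$.

For $t>s$ put $y_t=y_{t-1}/(\lambda\rho^{(t)})$. Each step lowers the valuation by at least $M$. So the first time $t_1$ with $y_{t_1}\notin\Ok$ satisfies $t_1\le C_1s$, for an integer $C_1$ independent of $M$. Assume $C_1s\le u$.

Suppose that steps $s$ and $t_1$ both go from a cube to a cube. Their classes have probability at least $1/(2A)$. By Lemma \ref{gain}(i), either $\phi_s=o(1)$ or $|\xi_s-y_s|\le1/\sqrt q$. In the second case also $|\xi_{t_1-1}-y_{t_1-1}|\le1/\sqrt q$, and Lemma \ref{gain}(ii) gives $\phi_{t_1}=o(1)$.

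We claim that this supposition has probability $1-o(1)$, conditionally on the first $s-2$ steps. Let $t_0\ge s$ be the first time with $y_{t_0}\notin\Gamma^2\Ok$. Then $t_0<t_1\le t_0+3$, and $t_1\ge t_0+2$ if $t_0>s$. So it is enough that the types at the times $s-1$, $s$, $t_0+1$, $t_0+2$, $t_0+3$ are cubes. Since $t_0$ is a stopping time, this fails with probability at most $C/L$.

Thus the conditional expectation of $\phi_s\cdots\phi_{C_1s}$ is $o(1)$. Apply this successively with $s=2(2C_1)^l$, $l=0,1,\dots$. We obtain $\lfloor\log u/\log(2C_1)\rfloor$ factors $o(1)$, which proves (\ref{eq:prod}) for large $M$. \qed

\begin{lemma}\label{long}
Put $s_0=M^8$, with $M$ large. Suppose that $h=h^{(j-\ell)}$ and $h^{(j)}=U^\ell h$, with $\ell\ge s_0$. Then
\[
\|z_j\|_{\Gamma^{s_0}\Ok}\le CM^{-8}\|h\|+C_f\ell^{-\alpha}.
\]
\end{lemma}

\Proof
Define $(\mathsf Pz)(\xi_0,\tau_0)=\E\,z(\xi_1,\tau_1)$. By stationarity of $w$, this is a contraction for the norm $\|\cdot\|_{\Q(i)}$. Start from $\xi_0\in\Gamma^{s_0}\Ok$, and iterate $z_l\le\mathsf Pz_{l-1}$ until $\xi_s\notin\Gamma\Ok$ or $s=j$. At that time $s\ge s_0$ and $\xi_s\in\Ok$. Hence on $\Gamma^{s_0}\Ok$,
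\[
z_j\le\sum_{s=s_0}^j\mathsf P^sz'_{j-s},
\]
where $z'_0=z_01_\Ok$ and $z'_l=z_l1_{\Ok\setminus\Gamma\Ok}$ for $l\ge1$.

Write the rotation accumulated in $s$ steps as $\omega^g$. Given the types, the steps from cube to cube add independent increments to $g$, each taking every value in $\{0,1\}^D$ with probability at least $1/(2A)$. There are at least $s/2$ such steps, except with probability $C2^{-s}$. By the usual concentration bound for random walks, every value of $g$ has probability at most $Cs^{-D/2}$. By (\ref{eq:box}) and the Cauchy--Schwarz inequality, a function $z$ supported on $\Ok_k$ therefore satisfies
\[
\|\mathsf P^sz\|_{\Q(i)}\le C(k/\sqrt s)^{D/2}\|z\|_{\Ok}.
\]

Take $u=\lceil s^{1/8}\rceil\ge M$ and $k=3bu\le Cs^{1/4}$. Apply the last inequality and (\ref{eq:PP}) to the part of $z'_{j-s}$ on $\Ok_k$, and Lemma \ref{digits} to the rest. This gives
\[
\|\mathsf P^sz'_{j-s}\|_{\Q(i)}\le Cs^{-D/8}H_{j-2s}=Cs^{-\alpha-1}H_{j-2s}.
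\]
Now sum over $s$, using $H_{j-2s}\le\|h\|$ for $2s\le\ell$ and $H_{j-2s}\le C_f$ otherwise. \qed

\begin{lemma}\label{plane}
If $N$ is large, then rare coincidence holds for all large $M$.
\end{lemma}

\Proof
Let $\ell>2s_0$. Let $\varphi_l$ be the cube component of $U^lh$, and let $\Pi$ be the projection onto the Fourier modes in $q\Ok$. By Lemma \ref{approx} it suffices to estimate $\Pi\varphi_\ell$. The same lemma, applied $2s_0$ times, gives
\[
\Pi\varphi_\ell=\sum_{s=1}^{2s_0}W^s(1-\Pi)\varphi_{\ell-s}+W^{2s_0}\Pi\varphi_{\ell-2s_0}
\]
up to an error $Cs_0L^{-1/2}\|h\|=o(1)\|h\|$. The last term has all its modes in $\Gamma^{s_0}\Ok$, and on those modes $\varphi_\ell$ is controlled by Lemma \ref{long}. Therefore
\begin{equation}\label{eq:short}
\|BU^\ell h\|\le\sum_{s=1}^{2s_0}\|W^s(1-\Pi)\varphi_{\ell-s}\|+o(1)\|h\|+C_f\ell^{-\alpha}.
\end{equation}

Fix $s$ and put $\varphi=(1-\Pi)\varphi_{\ell-s}$. Let $\psi_a$ be the restriction of $\varphi_{\ell-s}$ to a grain with label $a$, rescaled to the unit square. Then $A^{-1}\sum_a\|\psi_a\|^2\le2\|h\|^2$, and Lemma \ref{flat} gives $\|\widehat\varphi(\xi)\|\le Aq^{-1}\sum_a\|\widehat\psi_a(\xi/q)\|$. By (\ref{eq:PP}), the modes of $\varphi$ in $\varpi_\nu^k\Ok$ have total norm at most $C_0A^2(2^{-k}+q^{-1})\|h\|$.

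A sum of $s$ independent uniform variables on $\{0,\dots,N-1\}$ takes each value with probability at most $C_0/(N\sqrt s)$. Apply (\ref{eq:W}), (\ref{eq:box}) and the Cauchy--Schwarz inequality to the modes of $\varphi$ in $\Ok_k$. Together these estimates give
\[
\|W^s\varphi\|\le\Big(2\Big(\frac{C_0k}{N\sqrt s}\Big)^{D/2}+C_0DN^{2D}(2^{-k}+q^{-1})\Big)\|h\| .
\]
Take $k=\lceil\sqrt N\,s^{1/4}\rceil$. The terms not involving $q$ are summable over all $s\ge1$, and their sum tends to zero as $N\to\infty$. Fix $N$ so that this sum is at most $\varepsilon/2$. The terms involving $q$ contribute $Cs_0/q=o(1)$ to (\ref{eq:short}), and (\ref{eq:rare}) follows. \qed

\subsection{The main result}

\begin{theorem}\label{main}
For every $d\ge2$ there is a primitive substitution on finitely many rational convex polytopes in $\R^d$, with integer expansion factor and FLC, whose translation action is uniquely ergodic and has purely absolutely continuous spectrum. For $d=1$ no primitive substitution has such a spectrum.
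\end{theorem}

\Proof
Take the list of rotations from Lemma \ref{high} or Lemma \ref{plane}, let $M$ be large, and apply Theorem \ref{criterion}. Absolute continuity implies mixing by the Riemann--Lebesgue lemma. For $d=1$ the tiling has translational finite local complexity, so it is not mixing \cite{So}. \qed

\begin{cor}\label{rules}
For every $d\ge2$ the tiles of Theorem \ref{main} admit finitely many markings and matching rules with the following property. Tilings obeying the rules exist, and in every such tiling the set $\Lambda$ of reference points has diffraction
\[
\widehat\gamma={\rm dens}(\Lambda)^2\delta_0+I(\xi)\,d\xi,\qquad I\in L^1_{\rm loc}(\R^d).
\]
\end{cor}

\Proof
Goodman-Strauss \cite{GS} proved that for $d\ge2$ a substitution can be enforced by finite matching rules, so that admitted tilings exist and are all hierarchical. His hypothesis is that the boundaries of the prototiles are divided into finitely many edges such that inflated edges are unions of edges and siblings meet edge to edge.

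To meet it, refine the type of each tile by the patch of tiles touching it. By FLC there are finitely many refined types, and the refined type of a parent determines those of its children. Take as edges the $(d-1)$-dimensional intersections of a tile with its neighbours. Both conditions then hold. By \S2.2 and Theorem \ref{main}, every hierarchical tiling has diffraction of the stated form. \qed

\begin{remark}
The large expansion factor is used to absorb the losses $C^n$ in Theorem \ref{criterion} and to make the chambers rare. It would be interesting to have a version of the criterion without these losses, sharp enough to decide the spectral type of the quaquaversal tiling.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ad} F. Adiceam et al., Open problems and conjectures related to the theory of mathematical quasicrystals, Arnold Math. J. 2 (2016), 579--592.
\bibitem{AL} S. Akiyama and J.-Y. Lee, Overlap coincidence to strong coincidence in substitution tiling dynamics, European J. Combin. 39 (2014), 233--243.
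\bibitem{BFG} M. Baake, D. Frettl\"oh and U. Grimm, A radial analogue of Poisson's summation formula with applications to powder diffraction and pinwheel patterns, J. Geom. Phys. 57 (2007), 1331--1343.
\bibitem{BR} D. Berend and C. Radin, Are there chaotic tilings?, Comm. Math. Phys. 152 (1993), 215--219.
\bibitem{CR} J. H. Conway and C. Radin, Quaquaversal tilings and rotations, Invent. Math. 132 (1998), 179--188.
\bibitem{DK} F. M. Dekking and M. Keane, Mixing properties of substitutions, Z. Wahrsch. Verw. Gebiete 42 (1978), 23--33.
\bibitem{Dw} S. Dworkin, Spectral theory and X-ray diffraction, J. Math. Phys. 34 (1993), 2965--2967.
\bibitem{Fa} K. J. Falconer, On the Hausdorff dimensions of distance sets, Mathematika 32 (1985), 206--212.
\bibitem{Fr} N. P. Frank, Substitution sequences in $\Z^d$ with a non-simple Lebesgue component in the spectrum, Ergodic Theory Dynam. Systems 23 (2003), 519--532.
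\bibitem{FR} D. Frettl\"oh and C. Richard, Dynamical properties of almost repetitive Delone sets, Discrete Contin. Dyn. Syst. 34 (2014), 531--556.
\bibitem{GS} C. Goodman-Strauss, Matching rules and substitution tilings, Ann. of Math. 147 (1998), 181--223.
\bibitem{GD} U. Grimm and X. Deng, Some comments on pinwheel tilings and their diffraction, J. Phys. Conf. Ser. 284 (2011), 012032.
\bibitem{Ka} R. Kaufman, On Bernoulli convolutions, Contemp. Math. 26 (1984), 217--222.
\bibitem{Ke} H. Kesten, Symmetric random walks on groups, Trans. Amer. Math. Soc. 92 (1959), 336--354.
\bibitem{KS} E. R. Korfanty and N. Strungaru, Circles in diffraction, arXiv:2405.08215.
\bibitem{MPS} R. V. Moody, D. Postnikoff and N. Strungaru, Circular symmetry of pinwheel diffraction, Ann. Henri Poincar\'e 7 (2006), 711--730.
\bibitem{Qu} M. Queff\'elec, Substitution Dynamical Systems: Spectral Analysis, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.
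\bibitem{Ra} C. Radin, The pinwheel tilings of the plane, Ann. of Math. 139 (1994), 661--702.
\bibitem{Ra2} C. Radin, Space tilings and substitutions, Geom. Dedicata 55 (1995), 257--264.
\bibitem{Ru} D. Ruelle, Do turbulent crystals exist?, Physica A 113 (1982), 619--623.
\bibitem{So} B. Solomyak, Dynamics of self-similar tilings, Ergodic Theory Dynam. Systems 17 (1997), 695--738.
\bibitem{St} C. L. Stewart, On the representation of an integer in two different bases, J. Reine Angew. Math. 319 (1980), 63--72.
\bibitem{Sw} S. \'Swierczkowski, A class of free rotation groups, Indag. Math. 5 (1994), 221--226.
\end{thebibliography}

\end{document}
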